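# The elastic flow of networks through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The elastic flow of a network is known to exist until an edge collapses or the tangents at a junction become collinear. We continue the flow past both singularities. For every network of finite energy in $\mathbb R^n$ we construct a flow for all time. It changes its graph only finitely often, and it is a classical solution outside a closed set of times of zero $\frac14$-dimensional Hausdorff measure. Unless it vanishes in finite time, it converges to a stationary network. We also prove that both singularities occur. The main new ingredient is a bound on the displacement of a junction that does not depend on the angles there.

## 1. Introduction

### 1.1 The flow

Let $n\ge2$. A *network* $\Gamma$ is a finite graph with a curve $\gamma_e\in H^2([0,1];\mathbb R^n)$ of constant speed $\ell_e>0$ for each edge $e$, such that the edges at a vertex $v$ have a common endpoint $p_v$. Some vertices are *pinned* at given points. The others are *junctions*. Loops, multiple edges and crossings are allowed. So are closed $H^2$ curves without vertices, regarded up to shifts of the parameter.

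Let $\tau$ be the unit tangent, $\kappa=\tau_s$, and $\nabla_s$ the normal part of $\partial_s$. The energy, the internal force and the velocity are
$$E(\Gamma)=\int_\Gamma\big(1+\tfrac12|\kappa|^2\big)ds,\qquad F=\big(1-\tfrac12|\kappa|^2\big)\tau-\nabla_s\kappa,\qquad V=F_s=-\nabla_s^2\kappa-\tfrac12|\kappa|^2\kappa+\kappa .$$
The energy $\int(|\kappa|^2+\mu)\,ds$, $\mu>0$, reduces to $E$ by scaling.

At a junction $v$, orient the half-edges $i=1,\dots,m$ away from $v$ and put $R_v=\sum_iF^i$. The *elastic flow* is
$$(\gamma_t)^\perp=V\ \text{ on the edges},\qquad \kappa=0\ \text{ at all vertices},\qquad R_v=0\ \text{ at all junctions}.\tag{1.1}$$
A network is *stationary* if it satisfies these boundary conditions and $V=0$.

A junction is *degenerate* if the $\tau^i$ lie on one line. It is *flat* if moreover $\sum_i\tau^i=0$. A junction of odd order is never flat. With $P^i$ the projection onto $(\tau^i)^\perp$, put
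$$\theta_v=\min_{|\xi|=1}\max_i|P^i\xi|,\qquad \lambda(\Gamma)=\min_{e,v}\Big\{\ell_e,\ \theta_v+\big|\textstyle\sum_i\tau^i\big|\Big\}.$$
Thus $\theta_v=0$ exactly when $v$ is degenerate. If all junctions are triple, $\lambda$ is bounded away from zero exactly when the lengths are. A *classical solution* is a smooth solution of (1.1) without degenerate junctions.

### 1.2 Previous results

The flow was proposed by Barrett, Garcke and Nürnberg [2]. Short-time existence is due to Garcke, Menzel and Pluda [10, 11] and to Dall'Acqua, Lin and Pozzi [6].

The long-time theory is conditional. By [11] and [5], the classical solution is global unless a length or some $\theta_v$ has lower limit zero. If both stay bounded below, a triod converges along a sequence of times [5]. See [13] for a survey. Recently Benatti and Pluda [3] extended conditional existence to general boundary conditions and higher-order energies, leaving the asymptotic behaviour open.

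The definition of the flow past singularities is posed as a problem in [11]. To our knowledge, no continuation past either singularity was known, and full convergence of networks was open even for global classical solutions.

### 1.3 Results

We allow three *reductions* of a network.

* **Contraction.** An edge of length zero, which can occur in a limit of networks, is contracted to a vertex. The vertex is pinned if one of the two ends was. Isolated vertices are dropped.
* **Erasure.** At a flat junction the half-edges are joined in opposite pairs into $H^2$ arcs, and the vertex is forgotten.
* **Zip.** At a degenerate junction that is not flat, the half-edges split by direction into a majority and a possibly empty minority. If the majority half-edges coincide along an arc, the junction is moved along that arc. This shortens the majority and prolongs the minority.

Contraction and erasure change neither the energy nor the curves in space. A zip lowers the energy. It changes the image only if the minority is empty, in which case it retracts a dangling arc. No reduction applies to a network with positive lengths and no degenerate junction.

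**Theorem A (global existence and partial regularity).** *Let $\Gamma_0$ be any network. There are finitely many times $0=T_0<\dots<T_K<T_{K+1}=\infty$ and networks $\Gamma(t)$, $t\ge0$, possibly empty, with the following properties.*

*(a) On each $[T_k,T_{k+1})$ the graph is fixed and $t\mapsto\Gamma(t)$ is continuous in $C^1$. Throughout $(T_k,T_{k+1})$ the open edges, written locally as graphs, are smooth solutions of $(\gamma_t)^\perp=V$.*

*(b) Let $\Sigma$ consist of $T_0,\dots,T_K$ and the times at which a junction is degenerate. Then $\Sigma$ is closed, $\Gamma$ is a classical solution outside $\Sigma$, and*
$$\mathcal H^{1/4}(\Sigma)=0 .$$

*(c) If $t_0\notin\Sigma$ or $t_0\in\{T_0,\dots,T_K\}$, then $E(\Gamma(t))+\int_{t_0}^t\int|V|^2\,ds\,dt'\le E(\Gamma(t_0))$ for all $t\ge t_0$.*

*(d) $\Gamma(0)$ is obtained from $\Gamma_0$ by finitely many reductions. As $t\uparrow T_k$, $1\le k\le K$, each connected component either shrinks to length zero and is discarded, or converges in the Hausdorff distance. The network $\Gamma(T_k)$ is obtained by finitely many reductions from a $C^1$ limit point of the remaining components.*

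*(e) If $\Gamma_0$ is the nondegenerate initial value, attained in $C^3$, of a classical solution, then $\Gamma$ extends the maximal classical solution.*

**Theorem B (convergence).** *Unless it is empty for $t\ge T_K$, the flow constructed in Theorem A converges in the Hausdorff distance to a stationary network $\Gamma_\infty$ as $t\to\infty$. No subsequence or translation is needed. Also $E(\Gamma(t))\to E(\Gamma_\infty)$ along $t\notin\Sigma$. If $\liminf_{t\to\infty}\lambda(\Gamma(t))>0$, then $\Sigma$ is bounded and the convergence holds in $C^3$.*

A *triod* consists of three edges joining one junction to pinned points $Q_1,Q_2,Q_3$.

**Corollary C.** *If a triod has energy less than $\min_k\sum_{i\ne k}|Q_i-Q_k|$, then $K=0$. Its flow is a continuous family of triods for all time, is classical for large times, and converges in $C^3$ to a stationary triod.*

Singularities were anticipated in [11], and [3] remarks that examples exist. We know of no published proof, so we include one.

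**Theorem D (both singularities occur).** *There are smooth planar triods whose classical flow ends at a finite time in each of the following ways.*

*(i) The junction stays uniformly nondegenerate and one length has lower limit zero.*

*(ii) The junction degenerates while the lengths stay bounded below. This occurs under the hypothesis of Corollary C.*

We do not prove uniqueness after a singular time, or that $\Sigma$ is finite. The reductions are a modelling choice: collapsed edges do not reopen, and erasing a flat junction of order at least four may disconnect the graph.

### 1.4 Method

The energy controls only the normal velocity. When the tangents at a junction are almost collinear, the junction can slide along the network with almost no normal motion. Our main estimate, Theorem 3.5, shows that sliding nevertheless costs energy: the displacement in time $\Delta t$ is at most $2(\Delta t)^{1/4}$ plus a multiple of the energy dissipated. The reason is that the force balance at a non-flat junction requires jumps of the first and third derivatives whose product is bounded below, and this condition is scale invariant.

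We approximate by flows with junction drag, as in models of grain growth [8], and use time plus dissipation as a parameter, as for rate-independent systems [7]. The bound on $\Sigma$ is a density argument in the spirit of [4]. Convergence follows the Łojasiewicz–Simon method [12, 15]. Our gradient inequality is obtained in finite dimensions and is uniform in the lengths and angles.

## 2. Flows with junction drag

All networks below have energy at most a fixed $E_0$. Constants depend on $n$, $E_0$ and the graph unless stated otherwise. We write $\|\cdot\|$ for the $L^2(ds)$ norm and $\mathcal E_\Gamma$ for the measure $(1+\frac12|\kappa|^2)ds$ on $\mathbb R^n$.

Since $\int_0^1|\gamma_{xx}|^2dx=\ell^3\int|\kappa|^2ds$, networks of bounded energy are precompact in $C^1$, up to translations of unpinned components. Limits may have edges of length zero. For continuous $\phi\ge0$, the integral $\int\phi\,d\mathcal E_\Gamma$ is lower semicontinuous.

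**Lemma 2.1.** *Let $\Gamma$ be smooth with $\kappa=0$ at the vertices, and let $N\ge1+\|V\|^2$. Then, with no lower bound on the lengths,*
$$\|\kappa_{ss}\|\le CN^{1/2},\quad\|\kappa_s\|\le CN^{1/4},\quad\|\kappa\|_\infty\le CN^{1/8},\quad\|\kappa_s\|_\infty\le C\|\kappa\|^{1/4}N^{3/8}.$$

*Proof.* On each edge every component of $\kappa$ and of $\kappa_s$ has a zero. Hence $\|\kappa\|_\infty^2\le2\|\kappa\|\|\kappa_s\|$ and $\|\kappa_s\|_\infty^2\le2\|\kappa_s\|\|\kappa_{ss}\|$. Integration by parts gives $\|\kappa_s\|^2\le\|\kappa\|\|\kappa_{ss}\|$. Since $F=(1-\frac32|\kappa|^2)\tau-\kappa_s$,
$$|\kappa_{ss}|\le|V|+C(|\kappa|+|\kappa|^3+|\kappa||\kappa_s|).$$
So $\|\kappa_{ss}\|\le\|V\|+C(1+\|\kappa_{ss}\|)^{3/4}$, and all four bounds follow. ∎

For $0<\varepsilon\le1$, an *$\varepsilon$-flow* is a smooth solution of (1.1) with $R_v=0$ replaced by
$$\varepsilon\dot p_v=R_v .$$
Degenerate junctions are allowed. A $0$-flow is a classical solution. Let $W^{1,4}_q=W^1_q(L^q)\cap L^q(W^4_q)$.

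**Proposition 2.2 (local theory).** *Let $\varepsilon\in[0,1]$, and let $\Gamma$ be an $H^4$ network with $\kappa=0$ at the vertices. If $\varepsilon=0$, assume $R_v=0$ and $\theta_v>0$ at all junctions. Then there is a solution starting from $\Gamma$ with a parametrisation in $W^{1,4}_8$. It is unique in this class up to reparametrisation, and smooth for positive times. Its existence time is bounded below in terms of $\varepsilon$, an $H^4$ bound, a lower bound on the lengths and, if $\varepsilon=0$, a lower bound on the $\theta_v$.*

*Proof.* For $\varepsilon=0$ this is [11, §§3–5], stated there for planar triple junctions; see [3] for general planar networks. One chooses the tangential velocity so that $\gamma_t=-|\gamma_x|^{-4}\gamma_{xxxx}+{}$lower order terms, imposes $\gamma_{xx}=0$ at the ends, and combines Solonnikov's linear theory [16] with the contraction principle. The dimension and the order of the junctions enter only through the Lopatinskii–Shapiro condition. That condition is verified for nondegenerate junctions of any order in $\mathbb R^n$ in [6].

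For $\varepsilon>0$, use the same tangential velocity and write the junction condition as the Dirichlet condition
$$\gamma^i=b(t):=p_v(0)+\varepsilon^{-1}\int_0^tR_v\,dt' .$$
The linear problem now splits into scalar problems on single edges with $\gamma$ and $\gamma_{xx}$ prescribed. These are solvable in $W^{1,4}_8$ for $b\in W_8^{31/32}(0,T)$ [16]. Since $W^{1,4}_8\subset C([0,T];C^3)$, the map $\gamma\mapsto b\in W^1_8(0,T)$ has Lipschitz constant $O(T^{1/8})$ on bounded sets with fixed initial value. So the same contraction argument applies.

The smoothing argument also applies: $R_v$ costs $\frac34$ of a time derivative and the integral gains one. The reparametrisation argument for uniqueness is carried out edge by edge and is unchanged. ∎

Write $\gamma_t=V+\varphi\tau$ and $f^\circ=f_t-\varphi f_s$. On each edge,
$$\frac d{dt}\int f\,ds=\int\big(f^\circ-\langle\kappa,V\rangle f\big)ds+[\varphi f],\qquad(f_s)^\circ=(f^\circ)_s+\langle\kappa,V\rangle f_s,$$
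$$\tau^\circ=\nabla_sV,\qquad\kappa^\circ=V_{ss}+\langle\kappa,V\rangle_s\tau+2\langle\kappa,V\rangle\kappa .$$
Take $f=\phi(\gamma)(1+\frac12|\kappa|^2)$ with $\phi\in C^2_b(\mathbb R^n)$ and integrate by parts twice. The boundary term is $[\phi F\cdot\gamma_t]$. Therefore
$$\begin{aligned}\frac d{dt}\int\phi\,d\mathcal E_\Gamma={}&-\int\phi|V|^2ds-\varepsilon\sum_v\phi(p_v)|\dot p_v|^2\\&+\int V\cdot\Big(\big(1+\tfrac12|\kappa|^2\big)\nabla\phi+2\phi_s\nabla_s\kappa+\phi_{ss}\kappa\Big)ds .\end{aligned}\tag{2.1}$$
By Lemma 2.1 the last integral is at most $C\|\phi\|_{C^2}(\|V\|+\|V\|^{3/2})$ in absolute value. For $\phi=1$ we get
$$E'=-D,\qquad D:=\|V\|^2+\varepsilon\sum_v|\dot p_v|^2 .$$

The next computation differentiates the dissipation, as in [3, 5].

**Lemma 2.3.** *Let $c_0>0$. Suppose that all lengths are at least $c_0$, and that either $\varepsilon\ge c_0$ or all $\theta_v\ge c_0$. Then an $\varepsilon$-flow satisfies*
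$$D'+\|V_{ss}\|^2\le C(c_0)(1+D)^2 .$$

*Proof.* We have $V^\circ=(F^\circ)_s+\langle\kappa,V\rangle V$ and $F^\circ=-(\kappa^\circ)_s+G$, where
$$G=\big((1-\tfrac32|\kappa|^2)\tau\big)^\circ-\langle\kappa,V\rangle\kappa_s .$$
Two integrations by parts give, on each edge,
$$\frac d{dt}\frac12\int|V|^2=\int\Big(-V_{ss}\cdot\kappa^\circ-V_s\cdot G+\tfrac12\langle\kappa,V\rangle|V|^2\Big)+\Big[V\cdot F^\circ+V_s\cdot\kappa^\circ+\tfrac12\varphi|V|^2\Big].$$
At an endpoint $\kappa=0$ for all times, so $\kappa^\circ=-\varphi\kappa_s$ and $F\cdot\tau=1$. Differentiating the second identity gives $\tau\cdot F_t=\kappa_s\cdot V_s$. Also $V=\dot p-\varphi\tau$ and $F^\circ=F_t-\varphi V$. The expression in brackets thus equals
$$\dot p\cdot F_t-2\varphi\,\kappa_s\cdot V_s-\tfrac12\varphi|V|^2 .$$
It vanishes at pinned vertices. At a junction its first term contributes $-\dot p_v\cdot\dot R_v=-\frac\varepsilon2\frac d{dt}|\dot p_v|^2$. Hence
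$$\begin{aligned}D'+\tfrac32\|V_{ss}\|^2\le{}&C\int(1+|\kappa|^2)|V_s|^2+(|\kappa_s|^2+|\kappa|^4)|V|^2+|\kappa||V|^3\\&+C\max_v|\dot p_v|\big(\|\kappa_s\|_\infty\|V_s\|_\infty+\|V\|_\infty^2\big).\end{aligned}$$

Put $N=1+D$ and $W=\|V\|+\|V_{ss}\|$. Interpolation gives
$$\|V\|_\infty\le CN^{3/8}W^{1/4},\qquad\|V_s\|_\infty\le CN^{1/8}W^{3/4},\qquad\|V_s\|^2\le CN^{1/2}W.$$
If $\varepsilon\ge c_0$, then $|\dot p_v|\le CN^{1/2}$. If $\theta_v\ge c_0$, then $|\dot p_v|\le C\|V\|_\infty$, because $P^i\dot p_v=V^i$. With Lemma 2.1, the right side is at most a constant times
$$N^{3/4}W+N^{7/4}+N^{3/2}W^{1/4}+\big(N^{1/2}+N^{3/8}W^{1/4}\big)\big(N^{1/2}W^{3/4}+N^{3/4}W^{1/2}\big).$$
Every monomial has total degree less than two. Young's inequality finishes the proof. ∎

Under these hypotheses $(\log(1+D))'\le C(1+D)$, while $\int D\,dt\le E_0$. Every time interval of length $h$ contains a time with $D\le E_0/h$. So if the hypotheses hold on $[t_0-h,t_0+h']$, $h,h'\le1$, then
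$$\sup_{[t_0,t_0+h']}D+\int_{t_0}^{t_0+h'}\|V_{ss}\|^2dt\le C(c_0,h).\tag{2.2}$$
By Lemma 2.1 and Proposition 2.2, *an $\varepsilon$-flow with $\varepsilon>0$ exists as long as its lengths stay bounded below.* For $\varepsilon=0$ we recover the continuation criterion of [5, 11].

Suppose a piece of an edge is the graph of $u(t,x)\in\mathbb R^{n-1}$ with $|u_x|\le\eta\le1$. Then $V=(0,u_t)^\perp$, so $|u_t|\le2|V|$, and the flow equation reads
$$u_t=-\frac{u_{xxxx}}{(1+|u_x|^2)^2}+g(u_x,u_{xx},u_{xxx}),\qquad|g|\le C\big(\eta|u_{xx}||u_{xxx}|+|u_{xx}|^3+|u_{xx}|\big),\tag{2.3}$$
with $g$ real analytic. By Lemma 2.1 and the energy identity, such graphs of $\varepsilon$-flows over a fixed rectangle are bounded in $W^{1,4}_2$, up to additive constants, independently of $\varepsilon$.

**Lemma 2.4 (interior regularity).** *A solution $u\in W^{1,4}_2((-h,0)\times(-r,r))$ of (2.3) is smooth on $(-h,0]\times(-r,r)$, with local bounds depending only on its norm, $h$ and $r$. Moreover $u(0,\cdot)$ is real analytic.*

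*Proof.* The parabolic Sobolev embeddings show that $u_x$ is Hölder continuous, $u_{xx}\in L^{10}$ and $u_{xxx}\in L^{10/3}$. So $g\in L^{5/2}$. Interior $L^q$ regularity [16] and the same embeddings give successively $u\in W^{1,4}_{q,\mathrm{loc}}$ for $q=\frac52,4,20$. Then $u_{xxx}$ is Hölder continuous, and Schauder estimates give smoothness.

For analyticity we use Angenent's parameter trick [1]. On a smaller rectangle, let $\chi$ be a cutoff that vanishes near the parabolic boundary and has $\chi(0,x_0)=1$. The function $u^y(t,x)=u(t,x+y\chi(t,x))$ has the same initial and Dirichlet data as $u$. It solves an equation $\Phi(y,u^y)=0$, where $\Phi:\mathbb R\times W^{1,4}_8\to L^8$ is analytic near $(0,u)$. The derivative of $\Phi$ in the second variable, with zero initial and Dirichlet data, is an isomorphism [16]. By the analytic implicit function theorem, $y\mapsto u^y(0,x_0)=u(0,x_0+y)$ is analytic. ∎

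## 3. The motion of a nearly degenerate junction

### 3.1 Charts

Fix a network $\Gamma_*$ without flat junctions. Let $\zeta\le\frac18$ be a small constant, to be chosen depending only on $n$, $E_0$ and the graph. Choose $\eta\le\zeta$ with $\eta\le\theta_v/8$ at every nondegenerate junction of $\Gamma_*$.

Cover the edges by short overlapping parameter intervals. There is a closed $C^1$ ball $\mathcal U$ about $\Gamma_*$ such that, on each of these intervals, every $\Gamma\in\mathcal U$ is a graph of slope at most $\eta$ over a tangent line of $\Gamma_*$. After shrinking $\mathcal U$, we restrict the graphs to domains that do not depend on $\Gamma$, in such a way that they still cover $\Gamma$.

The exception is at a vertex $v$. There each half-edge is a graph over its own tangent line at $v$ in $\Gamma_*$. Its domain runs from the projection of $p_v$ to a fixed point at distance $r$ from $p_v(\Gamma_*)$. We arrange that $|p_v-p_v(\Gamma_*)|\le r/8$ on $\mathcal U$. Two networks in $\mathcal U$ with the same graph functions differ by a reparametrisation, so they are equal.

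At a degenerate junction $v$ of $\Gamma_*$, choose coordinates in which $p_v(\Gamma_*)=0$ and the tangents of $\Gamma_*$ are $\sigma_i\mathbf e_1$, $\sigma_i=\pm1$. Since $v$ is not flat,
$$\textstyle\sum_i\sigma_i\ne0 .$$
For $\Gamma\in\mathcal U$ put $a=p_v\cdot\mathbf e_1$. Half-edge $i$ is the graph of $u^i$ over $[a,r]$ if $\sigma_i=1$, and over $[-r,a]$ if $\sigma_i=-1$.

The first lemma says that $a$ is the only quantity not controlled by the normal velocity.

**Lemma 3.1.** *Let $\Gamma_j$ be $\varepsilon_j$-flows in $\mathcal U$ on intervals $I_j=[t_j,t_j']$. Suppose $A_j:=\int_{I_j}\|V\|\,dt\to0$, and $\operatorname{osc}_{I_j}a\to0$ at each degenerate junction of $\Gamma_*$. Then $\|\Gamma_j(t_j')-\Gamma_j(t_j)\|_{C^1}\to0$.*

*Proof.* Let $v$ be a junction and suppose $d=\operatorname{osc}_{I_j}p_v>0$. Each half-edge at $v$ is defined, for all $t\in I_j$, over a fixed interval of length $d$ lying within distance $2d$ of the projection of $p_v$. On this interval its graph function changes by at most $2A_j$ in $L^2$. So, with the projections $P^i$ of $\Gamma_*$,
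$$\operatorname{osc}_{I_j}P^ip_v\le4\eta d+2d^{-1/2}A_j .$$
If $v$ is nondegenerate in $\Gamma_*$, this gives $\theta_vd^{3/2}\le4A_j$. If it is degenerate, it gives $d\le2\operatorname{osc}a+4d^{-1/2}A_j$. In both cases $d\to0$.

Take any common subsequence along which $\Gamma_j(t_j)$ and $\Gamma_j(t_j')$ converge. The limits have the same vertices. They have the same graph functions because $A_j\to0$. So they are equal. ∎

### 3.2 Force balance and jumps

Fix a degenerate junction $v$ of $\Gamma_*$ and an $\varepsilon$-flow in $\mathcal U$. Extend each $u^i$ by zero to $[-r,r]$ and put
$$U^i=\sigma_iu^i-\sigma_1u^1 .$$
Whatever the signs, the jump of $\partial_x^lU^i$ at $a$ is $\partial_x^lu^i(a)-\partial_x^lu^1(a)$. This jump vanishes for $l=0$ and $l=2$. Let $\alpha$ and $\beta$ be the largest norms, over $i$, of the jumps for $l=1$ and $l=3$.

Let $\mu_t$ be the projection to $[-r,r]$ of the measure $|V|^2ds$ on the graphs of the $u^i$, plus $\varepsilon|\dot p_v|^2\delta_{a(t)}$. Its mass is at most $D(t)$. Because $U^i$ is continuous across $a(t)$, its time derivative has no singular part, and
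$$|U^i_t|^2dx\le C\mu_t .\tag{3.1}$$

The constants in the next three lemmas do not depend on $\zeta$. Put $\rho_*=\min\{\zeta^2,r/8\}$.

**Lemma 3.2.** *If $\zeta$ is small and $|R_v|\le\frac12$, then $\alpha(1+\beta)\ge c>0$.*

*Proof.* At the junction $u^i_{xx}=0$, so
$$F^i=\tau^i-\kappa^i_s,\qquad\kappa_s^i=\sigma_i(0,u^i_{xxx})+O(\eta|u^i_{xxx}|).$$
The sum $\sum_i\kappa_s^i=\sum_i\tau^i-R_v$ is bounded. Hence
$$\big|\textstyle\sum_i\sigma_i\big|\,|u^1_{xxx}|\le C(1+\beta)+C\eta|u^1_{xxx}| .$$
Since $|\sum\sigma_i|\ge1$, we get $|F^i|\le C(1+\beta)$ for all $i$.

Let $\xi=\sigma_1\tau^1$. Then $|\xi-\sigma_i\tau^i|\le C\alpha$ and $F^i\cdot\tau^i=1$. Therefore $R_v\cdot\xi=\sum_i\sigma_i+O(\alpha(1+\beta))$, which proves the claim. ∎

**Lemma 3.3.** *Let $\zeta$ be small and $\rho\le\rho_*$. Suppose that at some time $u=u^i$ is defined on an interval $J$ with $\rho\le|J|\le3\rho$, and $\int_J|V|^2ds\le\zeta^2\rho^{-3}$. Then on $J$ the function $u$ differs by at most $C\zeta\rho^2$ from its cubic Taylor polynomial at any point of $\bar J$.*

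*Proof.* Put $Y=\rho^2\|u_{xxxx}\|_{L^2(J)}$. Since $\|u_{xx}\|_{L^2(J)}\le C$, interpolation on $J$ gives
$$\|u_{xx}\|_\infty\le C\rho^{-1/2}(1+Y)^{1/4},\qquad\|u_{xxx}\|_{L^2}\le C\rho^{-1}(1+Y)^{1/2}.$$
By (2.3),
$$Y\le C\rho^2\Big(\zeta\rho^{-3/2}+\eta\rho^{-3/2}(1+Y)^{3/4}+\rho^{-1}(1+Y)^{1/2}+1\Big)\le C\zeta\rho^{1/2}(1+Y).$$
Hence $Y\le C\zeta\rho^{1/2}$. The Taylor remainder is at most $C\rho^{3/2}Y$. ∎

**Lemma 3.4.** *Let $\zeta$ be small, $\rho\le\rho_*$, $\varepsilon\le\rho^3$ and $|t'-t''|\le16\rho^4$. Put $B=(a(t')-\rho,a(t')+\rho)$. If*
$$\mu_{t'}(B)\le\zeta^2\rho^{-3},\qquad\mu_{t''}(B)\le\zeta^2\rho^{-3},\qquad\Big|\int_{t'}^{t''}\mu_t(B)\,dt\Big|\le\zeta^2\rho,$$
*then $a(t'')\in B$.*

*Proof.* Suppose $a(t'')\notin B$, and fix $i$. By Lemma 3.3, $U^i(t'')$ is within $C\zeta\rho^2$ of a single cubic $q$ on $B$. On the two halves $B^\pm$ of $B$, the function $U^i(t')$ is within $C\zeta\rho^2$ of its one-sided cubic Taylor polynomials $q^\pm$ at $a(t')$. By (3.1),
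$$\|U^i(t')-U^i(t'')\|_{L^2(B)}\le C\zeta\rho^{5/2}.$$
Thus $\|q^\pm-q\|_{L^2(B^\pm)}\le C\zeta\rho^{5/2}$. Norms on the space of cubics are equivalent, so by scaling
$$|\partial_x^l(q^+-q^-)(a(t'))|\le C\zeta\rho^{2-l}.$$
At time $t'$ we therefore have $\alpha\le C\zeta\rho$ and $\beta\le C\zeta/\rho$, so $\alpha(1+\beta)\le C\zeta^2$. But $|R_v|^2=\varepsilon^2|\dot p_v|^2\le\varepsilon\mu_{t'}(B)\le\zeta^2$. For small $\zeta$ this contradicts Lemma 3.2. ∎

### 3.3 The displacement estimate

**Theorem 3.5.** *Let $\varepsilon\in[0,1]$. If an $\varepsilon$-flow lies in $\mathcal U$ on a compact time interval $I$ with $|I|\le\rho_*^4$, then*
$$\operatorname{osc}_Ia\le2|I|^{1/4}+C\zeta^{-2}\int_ID\,dt .$$

*Proof.* Let $\mu=\int_I\mu_t\,dt$ and $B_\rho(x)=(x-\rho,x+\rho)$. Call $x\in a(I)$ *quiet* if
$$\mu(B_\rho(x))\le\zeta^2\rho/16\quad\text{for all }\rho>0.$$
By the weak-type maximal inequality, the points that are not quiet have measure at most $C\zeta^{-2}\int_ID$. Since $a(I)$ is an interval, it suffices to show that any two quiet points are within $2|I|^{1/4}$ of each other.

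Let $x=a(\bar t)$ be quiet. Put $\rho_k=2^{-k}|I|^{1/4}$, and choose intervals $I=I_0\supset I_1\supset\cdots$ containing $\bar t$ with $|I_k|=\rho_k^4$. We prove by downward induction:
$$(\mathrm S_k)\qquad|a(t)-x|\le\rho_k\ \text{ on a subset of $I_k$ of measure at least }\tfrac23|I_k| .$$

*Small scales.* If $\varepsilon=0$, then $(\mathrm S_k)$ holds for large $k$ because $a$ is Lipschitz. If $\varepsilon>0$, it holds whenever $\rho_k^3\le8\varepsilon$. Indeed, suppose $a$ leaves $B_{\rho_k}(x)$ during $I_k$. Integrating between $\bar t$ and the nearest exit time gives
$$\rho_k^2\le\rho_k^4\,\varepsilon^{-1}\mu(B_{\rho_k}(x))\le\tfrac12\zeta^2\rho_k^2,$$
which is impossible.

*Inductive step.* Assume $(\mathrm S_{k+1})$, and that $\rho:=\rho_{k+1}$ satisfies $\rho^3>\varepsilon$. The set
$$X=\{t\in I_k:\mu_t(B_{2\rho}(x))>\zeta^2\rho^{-3}\}$$
has measure at most $\rho^4/8$. So there is $t'\in I_{k+1}\setminus X$ with $|a(t')-x|\le\rho$. Then $B_\rho(a(t'))\subset B_{2\rho}(x)$. Lemma 3.4 gives $a(t'')\in B_{2\rho}(x)$ for every $t''\in I_k\setminus X$. This proves $(\mathrm S_k)$.

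Thus $(\mathrm S_0)$ holds for every quiet point. For two quiet points the corresponding subsets of $I$ intersect, so the points are within $2\rho_0=2|I|^{1/4}$ of each other. ∎

**Corollary 3.6.** *For all $\lambda_0,\omega>0$ there is $\delta>0$, independent of $\varepsilon\in[0,1]$, such that every $\varepsilon$-flow satisfies, for $t\le t'$,*
$$\lambda(\Gamma(t))\ge\lambda_0,\quad t'-t+E(\Gamma(t))-E(\Gamma(t'))\le\delta\quad\Longrightarrow\quad\|\Gamma(t')-\Gamma(t)\|_{C^1}\le\omega .$$

*Proof.* Take counterexamples $\Gamma_j$ on $[t_j,t_j']$ with $\delta_j\to0$. After translating unpinned components and passing to a subsequence, $\Gamma_j(t_j)\to\Gamma_*$ with $\lambda(\Gamma_*)\ge\lambda_0$. Decrease $\omega$ and stop each flow when it first reaches distance $\omega$ from $\Gamma_j(t_j)$, so that it stays in $\mathcal U$. Then $A_j\le\delta_j$, and Theorem 3.5 and Lemma 3.1 give a contradiction. ∎

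## 4. Proof of Theorem A

### Step 1. Reductions terminate

We always zip along the longest arc common to the majority edges. Call the zip *long* if this arc is a whole edge. A long zip either collapses that edge or travels around a loop. A loop has total curvature at least $\pi$, so in the second case the energy drops by at least $\sqrt2\pi>4$.

Call contractions, erasures and long zips *major*. Contractions and erasures decrease the number of half-edges. So any process in which the energy and the number of half-edges never increase, and collapsed edges are contracted at once, contains only finitely many major reductions.

A zip that is not long ends at a point where the majority edges separate. It does not change the germs of the edges at other junctions. Between two major reductions, therefore, each junction is zipped at most once. Hence finitely many reductions lead to a *reduced* network, one to which no reduction applies.

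It now suffices to construct one stage. Given a reduced $\Gamma_0$, we construct a flow on an interval $[0,T)$ that satisfies (a)–(c). If $T<\infty$, we show that it ends as in (d), and that a component is discarded or a major reduction applies to the limit point. We then reduce and restart. Lower semicontinuity of $E$ gives (c) across the restarts, and there are only finitely many of them.

### Step 2. Compactness

Choose smooth networks with $\kappa=0$ at the vertices that converge to $\Gamma_0$ in $H^2$. Let $\Gamma_j$ be their $\varepsilon_j$-flows, with $\varepsilon_j\downarrow0$. Introduce the parameter
$$z=t+E(\Gamma_j(0))-E(\Gamma_j(t)).$$
Its inverse $t_j(z)$ is increasing and $1$-Lipschitz. Put $\hat\Gamma_j(z)=\Gamma_j(t_j(z))$.

For $k>1/\lambda(\Gamma_0)$, let $Z_{j,k}\in(0,\infty]$ be the first $z$ with $\lambda(\hat\Gamma_j(z))=1/k$. The flow exists up to that parameter. Pass to a subsequence with $Z_{j,k}\to Z_k$ for all $k$, and let $Z=\lim_k Z_k$. By Corollary 3.6, $Z_k>0$, and $Z_k<Z_{k+1}$ whenever $Z_k$ is finite.

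By the same corollary and the Arzelà–Ascoli theorem, we may assume that $t_j\to t(\cdot)$ and $\hat\Gamma_j\to\hat\Gamma$ in $C^1$, locally uniformly on $[0,Z)$. The path $\hat\Gamma$ is continuous, and $\lambda(\hat\Gamma)>0$. If $Z<\infty$, then $\lambda(\hat\Gamma(Z_k))=1/k$. If $Z=\infty$, then $t(z)\to\infty$.

### Step 3. A jump in time forces a zip

**Claim.** *Suppose $t(z)=t_0$ on $[z_1,z_2]\subset[0,Z)$, with $z_1$ minimal, and $\hat\Gamma$ is not constant there. Then $\Gamma_*:=\hat\Gamma(z_1)$ admits a zip. If $t_0>0$, it admits a long zip.*

If $t_0>0$, then $t(z)<t_0$ for $z<z_1$. Lemma 2.4 therefore applies, in the charts of $\Gamma_*$, on time intervals of fixed length ending at $t_j(z_1)$. So the open edges of $\Gamma_*$ are analytic, and $\hat\Gamma_j(z_1)\to\Gamma_*$ smoothly as graphs away from the vertices. If $t_0=0$, then $z_1=0$ and the convergence holds in $H^2$. In both cases the energy converges on compact parts of the open edges.

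Decrease $z_2$ so that $\hat\Gamma([z_1,z_2])$ lies in the interior of $\mathcal U$ and $\hat\Gamma(z_2)\ne\Gamma_*$. The intervals $I_j=[t_j(z_1),t_j(z_2)]$ have lengths tending to zero. Hence
$$\int_{I_j}\big(\|V\|+\|V\|^{3/2}\big)dt\to0.\tag{4.1}$$
By Lemma 3.1, some degenerate junction $v$ of $\Gamma_*$ has $a(z)\ne0$ for some $z\in[z_1,z_2]$. Choose the sign of $\mathbf e_1$ so that $a(z)>0$. Let $m_\pm$ be the number of $i$ with $\sigma_i=\pm1$.

Over $J=(0,a(z))$, the charts at $v$ contain $m_+$ arcs of $\Gamma_*$ and $m_-$ arcs of $\hat\Gamma(z)$. By (3.1), each $U^i$ is the same at $z_1$ and at $z$. It follows that all these $m_++m_-$ arcs coincide.

Apply (2.1) to the graphs at $v$ alone, with a nonzero cutoff $\phi(x)\ge0$ supported in $J$. By (4.1), lower semicontinuity at $z$ and convergence at $z_1$,
$$\int\phi\,d\mathcal E_{\hat\Gamma(z)}\le\int\phi\,d\mathcal E_{\Gamma_*},$$
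both integrals being taken over those graphs. Hence $m_-\le m_+$. Since $v$ is not flat, $m_-<m_+$. So the majority half-edges of $\Gamma_*$ coincide over $J$, and a zip applies. If $t_0>0$, analyticity makes them coincide until one of them ends. This proves the claim.

Admitting a long zip is a closed condition on $\{\lambda>0\}$. Let $Z^*>0$ be the first $z<Z$ at which $\hat\Gamma(z)$ admits one, and put $Z^*=Z$ if there is none. Let $T=\lim_{z\uparrow Z^*}t(z)$.

Since $\Gamma_0$ is reduced, the claim shows that $\hat\Gamma$ is constant on every level set of $t(\cdot)$ that meets $[0,Z^*)$. If $Z^*<\infty$, then $\hat\Gamma$ is not constant on any interval $[z,Z^*)$, by the definitions of $Z^*$ and $Z$. So $t(z)<T$ for all $z<Z^*$. Therefore
$$\Gamma(t(z)):=\hat\Gamma(z)$$
defines a continuous path on $[0,T)$, and $\Gamma_j\to\Gamma$ locally uniformly there. Lemma 2.4 now gives (a).

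### Step 4. Regular times

Call $t_0\in(0,T)$ *regular* if $\Gamma(t_0)$ has no degenerate junction. The regular times form an open set. Near such a time, (2.2) holds uniformly in $j$. So the $\Gamma_j$ are bounded in $L^\infty_tH^4$, and $\|V\|_\infty$ and $|\dot p_v|$ are bounded in $L^8_t$.

In the constant speed parametrisation, $\varphi_s-\langle\kappa,V\rangle$ is constant along each edge. Hence $|\gamma_t|\le C(\|V\|_\infty+\max_v|\dot p_v|)$, where on a closed curve we let the base point move normally. Also $|\gamma_{xxxx}|\le C(1+|V|)$. Thus the $\Gamma_j$ converge weakly in $W^{1,4}_8$ and uniformly in $C^3$. Since $|R_v|^2\le\varepsilon_jD\to0$, the limit solves (1.1). By Proposition 2.2 it is classical near $t_0$.

The energies converge at regular times and at $t=0$. Almost every time is regular. Indeed, by Fatou's lemma, for almost every $t$ there is a subsequence along which $D_j(t)$ is bounded. If $\Gamma(t)$ had a degenerate junction, then along that subsequence $R_v\to0$, $\alpha\to0$ and $\beta$ would be bounded, contradicting Lemma 3.2.

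The energy identities and Fatou's lemma now give (c). From (2.1) we also obtain, for regular $t<t'$ and for each connected component,
$$\Big|\int\phi\,d\mathcal E_{\Gamma(t')}-\int\phi\,d\mathcal E_{\Gamma(t)}\Big|\le C\|\phi\|_{C^2}\big(\Delta+\sqrt{(t'-t)\Delta}\big),\qquad\Delta=E(\Gamma(t))-E(\Gamma(t')).\tag{4.2}$$

### Step 5. The size of the singular set

We show that every $t_0\in(0,T)$ that is not regular satisfies
$$\limsup_{h\downarrow0}h^{-1/4}\int_{t_0-h}^{t_0}\|V\|^2dt>0.\tag{4.3}$$
For an integrable function, the set of points with this property is $\mathcal H^{1/4}$-null [9, §2.4.3]. So (4.3) completes the proof of (b).

Use the charts of $\Gamma_*=\Gamma(t_0)$ at a degenerate junction. As weak limits, the functions $U^i$ of $\Gamma$ lie in $H^1_tL^2_x$ near $t_0$. They satisfy (3.1) at almost every time, with $\varepsilon=0$. Hence Lemma 3.4 holds for $\Gamma$ whenever $t'$ and $t''$ are regular.

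Suppose (4.3) fails. Let $\rho_k=2^{-k}$, and choose regular times $t_k\in(t_0-\rho_k^4,t_0)$ with $\|V(t_k)\|^2=o(\rho_k^{-3})$. Put $a_k=a(t_k)$. For large $k$, Lemma 3.4 gives $|a_{k+1}-a_k|<\rho_k$.

Fix $i$, and let $q_k^\pm$ be the one-sided cubic Taylor polynomials of $U^i(t_k)$ at $a_k$. The interval $J^\pm=\{x:\rho_k<\pm(x-a_k)<2\rho_k\}$ lies on the same side of $a_k$ and $a_{k+1}$, within $3\rho_k$ of both. By Lemma 3.3 and (3.1),
$$\|q_k^\pm-q_{k+1}^\pm\|_{L^2(J^\pm)}\le C\zeta\rho_k^{5/2}.$$
Write $q_k^+-q_k^-=\alpha_k(x-a_k)+\frac16\beta_k(x-a_k)^3$. Comparing third and first derivatives at $a_k$ gives
$$|\beta_{k+1}-\beta_k|\le C\zeta/\rho_k,\qquad|\alpha_{k+1}-\alpha_k|\le C\zeta\rho_k+|\beta_{k+1}|\rho_k^2 .$$
Summing the first inequality from large scales downwards gives $|\beta_k|\le C\zeta/\rho_k$ for large $k$. Since $\Gamma(t_k)\to\Gamma_*$ in $C^1$ and the junction is degenerate, $\alpha_k\to0$. Summing the second inequality from $k$ to $\infty$ then gives $|\alpha_k|\le C\zeta\rho_k$.

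This holds for every $i$, with $C$ independent of $\zeta$. So $\alpha(1+\beta)\le C\zeta^2$ at $t_k$ for large $k$. For small $\zeta$ this contradicts Lemma 3.2.

### Step 6. The end of a stage

We use the following observation here and in Section 5.

**Lemma 4.1.** *Suppose the measures $\mathcal E_{\Gamma(t)}$ of a connected component are Cauchy in the norm dual to $C^2_b$ as $t\uparrow T\le\infty$ through regular times. Then either its energy tends to zero, or it stays bounded and converges in the Hausdorff distance to the support of the limit measure.*

*Proof.* The Cauchy property implies tightness, so there is a limit measure $\mathcal E_T$ of mass $\lim E$. If this mass is positive, the component stays bounded, because its diameter is at most $E_0$.

Let $\Gamma'$ be any $C^1$ limit point. Its image contains $\operatorname{supp}\mathcal E_T$, and $\mathcal E_{\Gamma'}\le\mathcal E_T$. The image is either a point or equal to $\operatorname{supp}\mathcal E_{\Gamma'}$. In both cases it equals $\operatorname{supp}\mathcal E_T$. Times that are not regular are covered by continuity. ∎

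If $T<\infty$, then (4.2) shows that the lemma applies to every component. If $Z^*<Z$, then $\Gamma(t)\to\hat\Gamma(Z^*)$, which admits a long zip. If $Z^*=Z$, then $\lambda(\Gamma(t(Z_k)))\to0$. In that case either a component is discarded, or a limit point has an edge of length zero or a flat junction. This proves (d) and completes the stage.

### Step 7. Consistency with the classical flow

Let the classical solution have maximal time $T_{\max}$. If $T_{\max}=\infty$, take every $\Gamma_j$ equal to it. Otherwise let $\Gamma_j$ be the classical solution up to time $T_{\max}-1/j$, and the $\varepsilon_j$-flow afterwards.

The energy identities and Corollary 3.6 hold on both pieces, and (2.3) holds across the switch. So the construction is unchanged, except that the smoothness argument of Step 4 is unavailable at the single time $T_{\max}$. That time belongs to $\Sigma$ by the continuation criterion. This proves (e). ∎

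## 5. Convergence

**Lemma 5.1.** *Fix a connected graph with at least one vertex, its pinned points, and a number $E_\infty$. There are $C,\delta>0$ and $\vartheta\in(0,\frac12)$ such that every smooth network with $\kappa=0$ at the vertices, $R_v=0$ at the junctions and $|E-E_\infty|\le\delta$ satisfies*
$$|E-E_\infty|^{1-\vartheta}\le C\|V\| .$$
*No lower bound on lengths or angles is required.*

*Proof.* We may assume that $\|V\|$ is small. After a translation if nothing is pinned, the vertices lie in a fixed bounded set. By Lemma 2.1, $\kappa$ and $F$ are bounded.

*A finite-dimensional function.* Orient each edge from $e^-$ to $e^+$. Consider parameters
$$y=\big((p_v)_v,\ (\ell_e,\xi_e,f_e)_e\big),\qquad p_v\in\mathbb R^n,\quad(\ell_e,\xi_e,f_e)\in\mathbb R\times S^{n-1}\times\mathbb R^n,$$
where $v$ runs over the junctions. Let $\bar\tau_e:\mathbb R\to S^{n-1}$ solve the pendulum equation
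$$\bar\tau''+|\bar\tau'|^2\bar\tau=-f_e+(f_e\cdot\bar\tau)\bar\tau,\qquad\bar\tau(0)=\xi_e,\quad\bar\tau'(0)=0.\tag{5.1}$$
Put
$$S_e(w)=\int_0^{\ell_e}\big(1+\tfrac12|w'|^2-f_e\cdot w\big)ds,\qquad\mathcal L(y)=\sum_e\Big(S_e(\bar\tau_e)+f_e\cdot(p_{e^+}-p_{e^-})\Big).$$
The function $\mathcal L$ is real analytic, including where some $\ell_e=0$.

*Comparison with the network.* Associate to the network the point $y$ given by its vertices, its lengths, $\xi_e=\tau_e(0)$ and $f_e=F_e(0)$. This point lies in a fixed compact set. The tangent $\tau_e$ solves (5.1) with $f_e$ replaced by $F_e(s)$, and $|F_e-f_e|\le\int|V|\le C\|V\|$. By Gronwall's lemma, $w_e=\tau_e-\bar\tau_e$ satisfies
$$\|w_e\|_{C^1[0,\ell_e]}\le C\|V\|.$$
In particular $|\bar\tau_e'(\ell_e)|\le C\|V\|$.

*The gradient.* Equation (5.1) is the Euler–Lagrange equation of $S_e$ on sphere-valued maps. So varying $\bar\tau_e$ contributes only a boundary term proportional to $\bar\tau_e'(\ell_e)$. Up to errors $O(\|V\|)$,
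$$\partial_{\xi_e}\mathcal L=0,\qquad\partial_{f_e}\mathcal L=p_{e^+}-p_{e^-}-\int\tau_e=0,\qquad\partial_{\ell_e}\mathcal L=1-(F_e\cdot\tau_e)(\ell_e)=0,\qquad\partial_{p_v}\mathcal L=-R_v=0 .$$
Hence $|\nabla\mathcal L(y)|\le C\|V\|$.

*The value.* We have
$$E-\mathcal L(y)=\sum_e\big(S_e(\tau_e)-S_e(\bar\tau_e)\big)=\sum_e\Big(\tfrac12\int|w_e'|^2+[\bar\tau_e'\cdot w_e]-\int(\bar\tau_e''+f_e)\cdot w_e\Big).$$
Here $\bar\tau_e''+f_e$ is a bounded multiple of $\bar\tau_e$, and $\bar\tau_e\cdot w_e=-\frac12|w_e|^2$. So $|E-\mathcal L(y)|\le C\|V\|^2$.

On a compact set, Łojasiewicz's inequality [12] gives $|\mathcal L-E_\infty|^{1-\vartheta}\le C|\nabla\mathcal L|$ wherever $\mathcal L$ is close to $E_\infty$. We may take $\vartheta<\frac12$. The last three estimates prove the lemma. ∎

**Proof of Theorem B.** We treat each connected component of the last stage separately. A closed curve without vertices is a classical solution for $t>T_K$, and it converges smoothly, up to reparametrisation, to a critical point by [14].

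For any other component, let $E_\infty$ be the limit of its energy along regular times, and put $H=E-E_\infty$. Then $H$ extends from the regular times to a nonincreasing function. By Lemma 5.1, $H'=-\|V\|^2\le-cH^{2-2\vartheta}$ for almost every large $t$. Hence
$$H(t)\le Ct^{-1-2b},\qquad1+2b=\frac1{1-2\vartheta},\quad b>0 .$$
For $t<t'\le3t$, the right side of (4.2) is at most $C\|\phi\|_{C^2}t^{-b}$, and $\int_t^{t'}\|V\|\le Ct^{-b}$. Summing over a geometrically growing sequence of regular times shows that the measures $\mathcal E_{\Gamma(t)}$ are Cauchy and that $\int^\infty\|V\|\,dt<\infty$.

Choose regular times $t_k\to\infty$ with $\|V(t_k)\|\to0$. The total length $L$ is bounded below along them. Otherwise all pinned vertices lie at one point $x_0$; if there are none, let $x_0$ be any point of the network. Integration by parts gives
$$\int\big(1-\tfrac12|\kappa|^2\big)ds=\int F\cdot\tau\,ds=-\int V\cdot(\gamma-x_0)\,ds\le L^{3/2}\|V\|.$$
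By Lemma 2.1, $|\kappa|\le CL$. For small $L$ the left side is at least $L/2$, a contradiction.

Thus $E_\infty>0$, and Lemma 4.1 gives Hausdorff convergence. By Lemma 2.1, a subsequence of $\Gamma(t_k)$ converges in $C^3$, with convergence of the energy. The limit edges of positive length have $V=0$, and $\kappa=0$ at their ends.

Contract the edges of length zero to obtain $\Gamma_\infty$. For a junction of $\Gamma_\infty$, add the identities $R_v=0$ over all junctions merged into it. The two end forces of a collapsing edge add up to $-\int V\,ds\to0$. So the force balance holds in the limit, and $\Gamma_\infty$ is stationary.

Finally suppose $\liminf\lambda(\Gamma(t))>0$. Then no edge was contracted and no junction of $\Gamma_\infty$ is flat. None is degenerate either, since a degenerate junction has $R_v\cdot\mathbf e_1=\sum\sigma_i$. Choose the neighbourhood $\mathcal U$ of $\Gamma_\infty$ to contain no degenerate network. The flow is classical while it lies in $\mathcal U$.

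Apply Lemma 3.1 on intervals starting at $t_k$. Since $\int_{t_k}^\infty\|V\|\,dt\to0$, the flow eventually stays in $\mathcal U$ and converges in $C^1$. By (2.2) it is bounded in $H^4$, so it converges in $C^3$. ∎

**Proof of Corollary C.** Let $\Lambda=\min_k\sum_{i\ne k}|Q_i-Q_k|$. Since $\ell_i\ge|Q_i-Q_k|-\ell_k$, every triod satisfies $\ell_k\ge\Lambda-E$. This holds also when zero lengths are allowed. So no edge can collapse, and there is no long zip, which would collapse one. A triple junction is never flat. Hence $K=0$ and $\lambda$ is bounded below, and Theorem B applies. ∎

## 6. Proof of Theorem D

Both examples are symmetric under reflection in the horizontal axis, which exchanges edges 1 and 2. Uniqueness preserves the symmetry. So the junction and edge 3 stay on the axis, and $\tau^3=\pm\mathbf e_1$.

**(i)** Let $Q_1=(0,1)$, $Q_2=(0,-1)$, $Q_3=0$. Start with three segments meeting at $(h,0)$, where $h>0$ is small. Add to edges 1 and 2 symmetric normal perturbations $b\,s^3\chi(s/\delta)$, where $\chi$ is a cutoff equal to one near zero. A suitable $b$, independent of $\delta$, gives $R_v=0$. For small $\delta$ we have $E\le2+2h$.

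Along the classical flow $\ell_1+\ell_2\ge2$, so
$$\ell_3+\tfrac12\|\kappa\|^2\le2h.$$
Therefore $\tau^1=\mathbf e_2+O(\sqrt h)$ and $\tau^2=-\mathbf e_2+O(\sqrt h)$. The junction is uniformly nondegenerate, and there
$$\Big|\sum_i\kappa_s^i\Big|=\Big|\sum_i\tau^i\Big|\ge\tfrac12.$$
Lemma 2.1 gives $1\le Ch^{1/8}(1+\|V\|^2)^{3/8}$. For small $h$ this forces $\|V\|\ge1$, so $T_{\max}<\infty$. Since $\ell_1,\ell_2\ge1$, the continuation criterion gives $\liminf_{t\uparrow T_{\max}}\ell_3=0$.

**(ii)** Let $Q_{1,2}=L(-\frac12,\pm\frac{\sqrt3}2)$ and $Q_3=(L,0)$, with $L$ large. Take the three segments from the origin, and modify edges 1 and 2 in the unit disc, symmetrically and independently of $L$. Make each of them straight near the origin, leaving in the original direction of the other.

This triod satisfies the boundary conditions, and its energy is at most $3L+C$. For large $L$ this is less than $\Lambda=2\sqrt3L$, so Corollary C applies. Every triod with these endpoints has length at least $3L$. Hence $\|\kappa\|\le C$ along the flow. Here and below, constants do not depend on $L$.

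Initially $\tau^1\cdot\mathbf e_2<0$ at the junction. By symmetry the junction is degenerate when this quantity vanishes, so it stays negative along the classical flow. Suppose $T_{\max}=\infty$. Then the flow converges to a symmetric stationary triod with $\tau^1\cdot\mathbf e_2\le0$ at the junction.

On its first edge $F$ is a constant $f$, and $L/2\le\ell_1\le4L$. Testing $V=0$ with $\kappa$ gives
$$\|\nabla_s\kappa\|^2+\|\kappa\|^2=\tfrac12\int|\kappa|^4\le\|\kappa\|^3\|\nabla_s\kappa\|,$$
so all these integrals are bounded. Averaging $|f|^2=(1-\frac12|\kappa|^2)^2+|\nabla_s\kappa|^2$ over the edge gives $|f|^2=1+O(1/L)$.

Now $|f-\tau|^2=|f|^2-1+|\kappa|^2$. So $\tau^1=f+O(L^{-1/2})$ at the junction, and the mean of $\tau$ over the edge is also $f+O(L^{-1/2})$. The vertical component of this mean is $\sqrt3L/(2\ell_1)\ge\sqrt3/8$. Hence $\tau^1\cdot\mathbf e_2>0$ at the junction for large $L$, a contradiction.

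So $T_{\max}<\infty$. The lengths stay bounded below, and therefore the junction degenerates. ∎
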